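\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\title[Scale-invariant restriction in arbitrary signature]{Scale-invariant restriction to paraboloids and cones of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a paraboloid of any dimension and signature, the local extension estimate for bounded data with an $R^\epsilon$ loss implies the full restriction conjecture, including the scaling line. It therefore also implies the cone restriction conjecture for the corresponding untruncated quadratic cone. For indefinite forms in three or more variables, the local estimate itself is not proved here. The main ingredient is an unconditional bilinear inverse theorem with polynomial bounds, which replaces the Whitney decomposition.
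\end{abstract}
\maketitle

\section{Introduction and main results}

In this article we reduce the restriction conjecture for every nondegenerate paraboloid and every nondegenerate quadratic cone, in its scale-invariant form, to a local estimate for bounded data on the paraboloid.

Let $d\geq 2$ and let $Q(\xi)=\xi\cdot M\xi$, where $M$ is a $d\times d$ diagonal matrix with entries $\pm1$. The extension operator for the graph of $Q$ is
\[
Ef(x,t):=\int_{\R^d}e^{i(x\cdot\xi+tQ(\xi))}f(\xi)\,d\xi .
\]
Put $n=d+2$. The null cone of any nondegenerate indefinite quadratic form on $\R^n$ is linearly equivalent to $\mathcal C=\{(\xi,\lambda,\tau):\lambda\tau=Q(\xi)\}$ for some such $Q$. Its extension operator, taken with the invariant measure $d\sigma=d\xi\,d\lambda/|\lambda|$, is
\[
E_{\mathcal C}f(x,y,t):=\int_{\R^{d+1}}e^{i(x\cdot\xi+y\lambda+tQ(\xi)/\lambda)}f(\xi,\lambda)\,d\sigma .
\]
The light cone corresponds to definite $Q$. For these surfaces, Stein's restriction conjecture \cite{Stein} takes the following form.

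\begin{conjecture}\label{conj}
Let $\frac{2(d+1)}{d}<p<\infty$ and $q'=\frac{d}{d+2}\,p$; equivalently, $\frac{2(n-1)}{n-2}<p<\infty$ and $q'=\frac{n-2}{n}\,p$. Then
\begin{align}
\|Ef\|_{L^p(\R^{d+1})}&\leq C_p\|f\|_{L^q(\R^d)},\label{par}\\
\|E_{\mathcal C}f\|_{L^p(\R^{n})}&\leq C_p\|f\|_{L^q(d\sigma)}.\label{cone}
\end{align}
\end{conjecture}

The relation between $p$ and $q$ is forced by dilations and is called the \emph{scaling line}. The conjectured estimates off this line, for compact pieces of the surfaces, follow by H\"older's inequality.

For the light cone, the conjectured range was reached by Barcel\'o \cite{Barcelo} for $n=3$, by Wolff \cite{Wolff} for $n=4$, and by Ou and Wang \cite{OW} for $n=5$. OpenAI \cite{OAI} has recently announced a proof of the local smoothing conjecture in all dimensions (see also \cite{XWang}), which gives the critical local restriction estimate for definite $Q$. In the definite case one passes to the scaling line by the bilinear argument of Tao, Vargas and Vega \cite{TVV}. This is done for the cone in \cite{OW} and for the sphere by Chung \cite{Chung}.

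That argument does not carry over to indefinite $Q$. Bilinear estimates fail in their usual range for caps separated in a null direction, and the Knapp examples are permuted by the noncompact group $O(Q)$. When $d=2$ there are only two null directions. Lee \cite{Lee} and Vargas \cite{Vargas} used a two-parameter Whitney decomposition in that case, and Stovall \cite{Stovall} refined it to reach the scaling line. Her theorem is the final step of the recent paper \cite{Hyp} on the hyperbolic paraboloid in $\R^3$. When $d\geq3$ the null directions form a continuum. Estimates off the scaling line are known, for instance from Hickman and Iliopoulou \cite{HI}, but we know of no counterpart of Stovall's theorem in the literature.

Our main result makes the passage to the scaling line in every dimension and signature.

\begin{theorem}\label{main}
For every $d\geq2$ and every $Q$ as above, the following are equivalent.
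\begin{enumerate}
\item[(a)] For all $\epsilon>0$, all $R\geq1$ and all $f$ supported in $[-1,1]^d$,
\[
\|Ef\|_{L^{2(d+1)/d}(B_R)}\leq C_\epsilon R^\epsilon\|f\|_{L^\infty}.
\]
\item[(b)] Estimate \eqref{par} holds for all $(p,q)$ in Conjecture \ref{conj}.
\end{enumerate}
Either statement implies that the cone estimate \eqref{cone} holds for all $(p,q)$ in Conjecture \ref{conj}.
\end{theorem}

We stress that Theorem \ref{main} is a reduction and falls short of Conjecture \ref{conj}: we do not prove (a) for indefinite forms with $d\geq3$. What it shows is that the scaling line, unbounded data and the cone add no difficulty beyond (a).

The same method applies to partial results.

\begin{theorem}\label{mainpq}
Let $\frac{2(d+1)}d\leq p_0\leq\frac{2(d+2)}d$ and $q_0'=\frac d{d+2}\,p_0$. Suppose that for all $\epsilon>0$, all $R\geq1$ and all $f$ supported in $[-1,1]^d$,
\begin{equation}\label{local}
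\|Ef\|_{L^{p_0}(B_R)}\leq C_\epsilon R^\epsilon\|f\|_{L^{q_0}}.
\end{equation}
Then \eqref{par} and \eqref{cone} hold whenever $p_0<p<\infty$ and $q'=\frac d{d+2}\,p$. In \eqref{par} the space $L^q$ may be replaced by the larger Lorentz space $L^{q,p}$.
\end{theorem}

The proof uses no Whitney decomposition. Let $|f|\leq 1_\Omega$ with $|\Omega|=1$. The task is to bound the measure of $\{|Ef|>1/N\}$ by $N^{p_0+\epsilon}$, so that the loss depends on the height of the level set rather than on the diameter of $\Omega$ or of the level set.

The main ingredient is an inverse theorem, Theorem \ref{inverse}. If the extensions of two such functions are large on a common set, then their supports both have large intersection with a single Knapp box. All bounds are polynomial. It is related to the refined Strichartz inequalities for the hyperbolic form in two variables \cite{RV,DMPS}, and we use it twice. Applied to one function, it reduces $\Omega$ to $N^{O(1)}$ boxes. Applied to two functions, it shows that boxes which are far apart in the symmetry group do not interact.

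We then organize the boxes with the sparse decomposition from Tao's $\epsilon$-removal argument \cite{Tao}, applied in the symmetry group as well as in physical space. The passage from the paraboloid to the cone is Nicola's slicing argument \cite{Nicola}.

The article is organized as follows. Section \ref{sec:pre} collects notation, symmetries and the sparse decomposition. The inverse theorem is proved in Section \ref{sec:inv}. In Section \ref{sec:small} we extend \eqref{local} from balls to arbitrary sets of controlled measure, and in Section \ref{sec:main} we prove the level set estimate. Theorems \ref{main} and \ref{mainpq} are deduced in Section \ref{sec:end}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $d$, the Lebesgue exponents, the constants in the assumed local estimate, and any parameters shown as subscripts. Exponents denoted by $O(1)$, and the constants $C_0,C_1,C_2$, depend only on $d$. The closed ball of radius $r$ about the origin, in $\R^d$ or $\R^{d+1}$, is $B_r$. We put
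\[
\gamma:=\frac{d+2}{d},\qquad \langle a,b\rangle:=a\cdot Mb,\qquad \Phi_z(\xi):=x\cdot\xi+tQ(\xi)\quad\text{for }z=(x,t).
\]
The scaling line is $p/q=p-\gamma$. The exponents in Theorem \ref{mainpq} satisfy
\begin{equation}\label{order}
2\leq q_0\leq p_0 .
\end{equation}

We use two classical facts, valid for every nondegenerate $Q$. The first is the Strichartz estimate \cite{Strichartz},
\begin{equation}\label{str}
\|Ef\|_{L^{2\gamma}(\R^{d+1})}\lesssim\|f\|_{L^2}.
\end{equation}
The second is the dispersive estimate $\|e^{itQ(D)}\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$.

\subsection{Symmetries and boxes}
Let $G$ be the group of affine maps $g(\xi)=A\xi+b$ with $A^TMA=M$. These maps preserve measure, and
\begin{equation}\label{sym}
\begin{split}
|E(f\circ g^{-1})(x,t)|&=|Ef(A^T(x+2tMb),t)|,\\
E(f(\cdot/r))(x,t)&=r^dEf(rx,r^2t).
\end{split}
\end{equation}
Both operations preserve the ratio $\|Ef\|_{L^p}/\|f\|_{L^q}$ on the scaling line. The ellipsoids $g(B_r)$ with $g\in G$ are the supports of the Knapp examples, and we call them \emph{boxes}.

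Put $\|g\|:=\|A\|+|b|$. Since $|\det A|=1$, we have $\|g\|\geq1$, and hence $\|gg'\|\leq\|g\|\,\|g'\|$. Therefore
\[
\dist(g,g'):=\log\max\big(\|g^{-1}g'\|,\|g'^{-1}g\|\big)
\]
is a pseudometric on $G$.

\begin{lemma}\label{boxes}
Let $g,g'\in G$, $r\geq1$ and $s\geq2$.
\begin{enumerate}
\item[(i)] If $\dist(g,g')\leq\log s$, then $g'(B_r)\subset g(B_{sr})$.
\item[(ii)] If $|g(B_s)\cap g'(B_s)|\geq1/s$, then $\dist(g,g')\leq C_1\log s$, where $C_1\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g^{-1}g'(\xi)=A\xi+b$. Part (i) holds because $|A\xi+b|\leq r\|g^{-1}g'\|$ on $B_r$.

In (ii), the set $\{\xi\in B_s:|A\xi+b|\leq s\}$ has measure at least $1/s$ and lies in a slab of width $2s/\|A\|$. Hence $\|A\|\lesssim s^{d+1}$. The set is nonempty, so $|b|\leq s+s\|A\|$. Now exchange $g$ and $g'$.
\end{proof}

\subsection{Sparse families}
The following is the covering argument of \cite{Tao}. We include the proof to make clear that it needs no doubling property, since $G$ may have exponential growth.

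\begin{lemma}\label{sparse}
Let $X$ be a pseudometric space with $m$ points. Let $k\geq1$, and let $\rho_0,\dots,\rho_k>0$ satisfy $\rho_{j+1}\geq2\rho_j$. Then $X$ can be partitioned into at most $km^{1/k}$ families with the following property. For each family there is $j<k$ such that the family is a disjoint union of clusters, each cluster lies within distance $2\rho_j$ of a center in $X$, and distinct centers are more than $\rho_{j+1}/2$ apart.
\end{lemma}

\begin{proof}
Put $\kappa=m^{1/k}$, and let $B(x,\rho)$ denote the closed ball in $X$. For $x\in X$, let $j(x)$ be the least $j\geq0$ with $\#B(x,\rho_{j+1})\leq\kappa^{j+1}$. Then $j(x)<k$, and $\#B(x,\rho_{j(x)})\geq\kappa^{j(x)}$.

Fix $j$. In $\{x:j(x)=j\}$ choose a maximal set $Z$ of points with mutual distances greater than $2\rho_j$. Assign each $x$ with $j(x)=j$ to a point of $Z$ within distance $2\rho_j$. This defines the clusters.

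The balls $B(z,\rho_j)$, $z\in Z$, are disjoint, and each has at least $\kappa^j$ points. If $z'\in Z$ is within $\rho_{j+1}/2$ of $z\in Z$, then $B(z',\rho_j)\subset B(z,\rho_{j+1})$. So there are at most $\kappa$ such $z'$, counting $z$ itself. A greedy coloring now divides $Z$ into at most $\kappa$ classes with the required separation.
\end{proof}

\section{A bilinear inverse theorem}\label{sec:inv}

Nothing in this section depends on \eqref{local}. Its main result is the following.

\begin{theorem}\label{inverse}
There is $C_0\geq5$ with the following property. Let $\Omega,\Omega'\subset\R^d$ have measure at most $1$, let $|f|\leq1_\Omega$ and $|f'|\leq1_{\Omega'}$, and let $0<\delta\leq1/2$. If
\[
\big|\{|Ef|>\delta\}\cap\{|Ef'|>\delta\}\big|\geq\delta,
\]
then there is $g\in G$ such that, with $r=\delta^{-C_0}$,
\[
|\Omega\cap g(B_r)|\geq1/r\qquad\text{and}\qquad|\Omega'\cap g(B_r)|\geq1/r .
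\]
\end{theorem}

We first find many approximate rectangles, with respect to $Q$, that have two vertices in each set.

\begin{lemma}\label{rect}
Under the hypotheses of Theorem \ref{inverse} there is $\xi\in\R^d$ such that
\[
S_\xi:=\big\{(a,b):\ \xi+a\in\Omega,\ \ \xi+b\in\Omega',\ \ \xi+a+b\in\Omega',\ \ |\langle a,b\rangle|\leq1\big\}
\]
has measure $\gtrsim\delta^{O(1)}$.
\end{lemma}

\begin{proof}
Choose a set $Y$ of measure $\delta$ on which $|Ef|$ and $|Ef'|$ both exceed $\delta$. Let $Y_k$ be the part of $Y$ with $t\in[k,k+1)$, and put $\mu=\max_{k\in\mathbb Z}|Y_k|$. We first show that $\mu\gtrsim\delta^{O(1)}$.

Let $h_k=1_{Y_k}Ef/|Ef|$. Since $\|f\|_{L^2}\leq1$,
\[
\delta^2\leq\int_Y|Ef|\leq\Big\|\sum_kE^*h_k\Big\|_{L^2}.
\]
The dual form of \eqref{str} gives $\|E^*h_k\|_{L^2}^2\lesssim|Y_k|^{1+\frac2{d+2}}$. If $T\geq1$ is an integer and $|k-l|>T$, the dispersive estimate gives
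\[
\Big|\int E^*h_k\,\overline{E^*h_l}\Big|\lesssim T^{-d/2}|Y_k|\,|Y_l|.
\]
Expanding the square, and using Cauchy--Schwarz when $|k-l|\leq T$, we obtain
\[
\delta^4\lesssim T\mu^{\frac2{d+2}}\delta+T^{-d/2}\delta^2 .
\]
Take $T$ to be a large multiple of $\lceil\delta^{-4/d}\rceil$. The last term is then absorbed, and $\mu\gtrsim\delta^{O(1)}$.

Fix $k$ with $|Y_k|=\mu$. Let $\chi\geq0$ be a Schwartz function with $\chi\geq1$ on $[0,1]$ and with Fourier transform supported in $[-2,2]$. By Plancherel's theorem in $x$,
\begin{align*}
\delta^4\mu&\leq\iint|Ef\,\overline{Ef'}|^2\,\chi(t-k)\,dx\,dt\\
&=(2\pi)^d\iint\Big|\int f(\xi)\overline{f'(\xi+b)}e^{-2it\langle\xi,b\rangle}\,d\xi\Big|^2\chi(t-k)\,db\,dt .
\end{align*}
Expand the square, writing the two frequency variables as $\xi$ and $\xi+a$. The integral in $t$ is bounded, and it vanishes unless $|\langle a,b\rangle|\leq1$. Hence $\delta^4\mu\lesssim\int_\Omega|S_\xi|\,d\xi$. The lemma follows because $|\Omega|\leq1$.
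\end{proof}

The next lemma turns the rectangles into a box. The orthogonality condition places the two sides in a pair of parallelepipeds which are essentially polar to each other. The fourth vertex then forces these parallelepipeds to be comparable.

\begin{lemma}\label{geom}
Let $|\Omega|,|\Omega'|\leq1$, and suppose that $|S_\xi|\geq\eta>0$. Then there are $g\in G$ and $r\lesssim\eta^{-2(d+1)}$ such that $\Omega\cap g(B_r)$ and $\Omega'\cap g(B_r)$ both have measure $\gtrsim\eta^{d+1}$.
\end{lemma}

\begin{proof}
After a translation we may assume that $\xi=0$. Write $S=S_0$ and $\eta_1=\eta^{d+1}/(d+1)$.

\emph{Step 1: two parallelepipeds.} We use a dependent random choice. By H\"older's inequality in $a\in\Omega$, the set of tuples $(a,b_0,\dots,b_d)$ with $(a,b_i)\in S$ for every $i$ has measure at least $\eta^{d+1}$. By symmetry, on a subset of measure at least $\eta_1$ the determinant of $b_1,\dots,b_d$ is nonzero and is the largest in absolute value among the determinants of $d$ of the $b_i$. On this subset, Cramer's rule gives $b_0=\sum_{i=1}^dc_ib_i$ with $|c_i|\leq1$.

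The tuple $(b_1,\dots,b_d)$ ranges over $(\Omega')^d$, which has measure at most $1$. We can therefore fix linearly independent $b_1,\dots,b_d$ such that the sets
\[
K:=\{a:|\langle a,b_i\rangle|\leq1\text{ for }1\leq i\leq d\},\qquad L:=\Big\{\sum_{i=1}^dc_ib_i:|c_i|\leq1\Big\}
\]
satisfy $|S\cap(K\times L)|\geq\eta_1$. In particular,
\begin{equation}\label{mass}
|\Omega\cap K|\geq\eta_1,\qquad|\Omega'\cap L|\geq\eta_1 .
\end{equation}
Note also that $|K|\,|L|=4^d$, and that $|\langle a,b\rangle|\leq d$ on $K\times L$.

\emph{Step 2: they are comparable.} Since $a+b\in\Omega'$ on $S$,
\[
\eta_1\leq\int_{\Omega'}|K\cap(c-L)|\,dc\leq2^d|K\cap L|.
\]
Here we used that, if $a_0\in K\cap(c-L)$, then $(K\cap(c-L))-a_0\subset2(K\cap L)$. It follows that $|K|,|L|\gtrsim\eta_1$. Since $|K|\,|L|=4^d$, also $|K|,|L|\lesssim\eta_1^{-1}$.

By John's theorem there is a linear map $T$ with $T(B_1)\subset K\cap L$ and $|\det T|\gtrsim\eta_1$. If $v\in K$, then $K$ contains the convex hull of $v$ and $T(B_1)$, whose volume is $\gtrsim|T^{-1}v|\,|\det T|$. The same applies to $L$. Hence
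\begin{equation}\label{contain}
K\cup L\subset T(B_{r_1})\qquad\text{for some }r_1\lesssim\eta_1^{-2}.
\end{equation}

\emph{Step 3: the box.} Since $T(B_1)\subset K\cap L$, the symmetric matrix $T^TMT$ has norm at most $d$. It has the same signature as $M$. So $T^TMT=O^T\Lambda O$, where $O$ is orthogonal and $\Lambda$ is diagonal with the same signs as $M$.

Put $U=|\Lambda|^{1/2}O$. Then $T^TMT=U^TMU$ and $\|U\|\leq\sqrt d$. The linear map $g=TU^{-1}$ belongs to $G$, and $T(B_{r_1})\subset g(B_{\sqrt d\,r_1})$. The lemma now follows from \eqref{mass} and \eqref{contain}.
\end{proof}

Theorem \ref{inverse} follows from Lemmas \ref{rect} and \ref{geom}. Since $\delta\leq1/2$, the implicit constants are absorbed by taking $C_0$ large.

\section{From balls to sets of controlled measure}\label{sec:small}

In this section and the next we assume \eqref{local}. The following proposition is a version of Tao's $\epsilon$-removal lemma \cite{Tao}.

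\begin{proposition}\label{small}
Let $L\geq2$ and $g\in G$. If $f$ is supported in $g(B_L)$ and $Y\subset\R^{d+1}$ has measure at most $L$, then for every $\epsilon>0$,
\[
\|Ef\|_{L^{p_0}(Y)}\lesssim_\epsilon L^\epsilon\|f\|_{L^{q_0}} .
\]
\end{proposition}

\begin{proof}
By \eqref{sym} we may assume that $f$ is supported in $B_1$, at the cost of allowing $|Y|\leq L^{d+3}$. We rename $L^{d+3}$ as $L$ and normalize $\|f\|_{L^{q_0}}=1$.

The part of $Y$ where $|Ef|\leq1/L$ contributes at most $1$. Let $X$ be a maximal $1$-separated subset of $\{|Ef|>1/L\}$. Since $|\nabla Ef|\lesssim1$, we have $|Ef|>1/(2L)$ on a ball of radius $\sim1/L$ about each point of $X$. By \eqref{str} it follows that $\#X\leq L^{C_2}$.

Apply Lemma \ref{sparse} to $X$ with $\rho_j=L^{A^j}$, where $A=2(2C_2+d+2)$. Consider one family, with centers $z_i$, and write $\rho=\rho_j\geq L$. The unit balls about the points of the family lie in $\bigcup_i(z_i+B_{3\rho})$. We claim that, for every $\epsilon'>0$,
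\begin{equation}\label{onefamily}
\sum_i\|Ef\|^{p_0}_{L^{p_0}(z_i+B_{3\rho})}\lesssim_{\epsilon'}\rho^{\epsilon'p_0}.
\end{equation}

Tile $[-1,1]^d$ by cubes $I$ of side $h=1/\lceil\rho^{C_2+d+2}\rceil$. Let $P$ be the operator which replaces a function by its average on each cube, and put $f_i=P(e^{i\Phi_{z_i}}f)$. For $z\in B_{3\rho}$,
\begin{equation}\label{approx}
|Ef(z_i+z)-Ef_i(z)|=\Big|\int e^{i\Phi_{z_i}}f\,\big(e^{i\Phi_z}-Pe^{i\Phi_z}\big)\Big|\lesssim h\rho .
\end{equation}
These errors contribute $\lesssim\rho^{C_2}\rho^{d+1}h\rho\lesssim1$ to \eqref{onefamily}.

Next, for every cube $I$ and every $z=(x,t)$ with $|z|\geq1$,
\[
\frac1{|I|}\Big|\int_Ie^{i\Phi_z}\Big|\lesssim h^{-1}|z|^{-1/2}.
\]
This is van der Corput's lemma in a single coordinate: use the first derivative if some $|x_l|\geq4|t|$, choosing the largest $|x_l|$, and the second derivative otherwise.

The centers are more than $\rho^A/2$ apart. Hence the Gram matrix of the functions $e^{i\Phi_{z_i}}$ in $L^2(I,d\xi/|I|)$ has absolute row sums $\lesssim1+\rho^{C_2}h^{-1}\rho^{-A/2}\lesssim1$. By Schur's test, $\sum_i|f_i|^2\lesssim P(|f|^2)$ pointwise. Since $q_0\geq2$,
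\[
\sum_i|f_i|^{q_0}\lesssim P(|f|^2)^{q_0/2}\leq P(|f|^{q_0}).
\]
Integrating and using $p_0\geq q_0$, we get $\sum_i\|f_i\|^{p_0}_{L^{q_0}}\lesssim1$. Now \eqref{onefamily} follows from \eqref{approx} and from \eqref{local} applied to each $f_i$.

Summing over the families,
\[
\|Ef\|_{L^{p_0}(Y)}\lesssim_{\epsilon'}kL^{C_2/k}L^{\epsilon'A^k}.
\]
Choose first $k$ large and then $\epsilon'$ small.
\end{proof}

\section{Main level set argument}\label{sec:main}

\begin{proposition}\label{level}
Let $|f|\leq1_\Omega$, where $\Omega\subset\R^d$ has measure at most $1$. Then for all $N\geq1$ and $\epsilon>0$,
\[
|\{|Ef|>1/N\}|\lesssim_\epsilon N^{p_0+\epsilon}.
\]
\end{proposition}

\begin{proof}
Put
\[
Y=\{|Ef|>1/N\},\qquad\delta=\frac1{2N},\qquad r=\delta^{-C_0}.
\]
By \eqref{str}, $|Y|\lesssim N^{2\gamma}\leq N^4$. We may therefore assume that $N$ is large, so that $|Y|\leq r$.

\emph{Step 1: reduction to few boxes.} If $|\{|Ef|>\delta\}|\geq\delta$, apply Theorem \ref{inverse} with $f'=f$. It gives $g_1\in G$ such that $\Omega_1:=\Omega\cap g_1(B_r)$ has measure at least $1/r$. Remove $\Omega_1$ from $\Omega$, restrict $f$ to the remainder, and repeat.

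The process stops after $m\leq r$ steps. We obtain disjoint sets $\Omega_i\subset g_i(B_r)$ and a decomposition
\begin{equation}\label{greedy}
f=f_0+\sum_{i=1}^mf1_{\Omega_i},\qquad|\{|Ef_0|>\delta\}|<\delta .
\end{equation}
If $m=0$ we are done. Otherwise, apply Lemma \ref{sparse} to $\{1,\dots,m\}$, with the pseudometric $\dist(g_i,g_{i'})$ and the radii
\[
\rho_j=A^j\log r,\qquad A:=12C_0C_1 .
\]
This produces at most $kr^{1/k}$ families.

\emph{Step 2: the clusters of one family do not interact.} Fix a family, with its index $j$, and put $s=e^{\rho_j}=r^{A^j}$. Label each cluster by its center $\nu$. Let $\Omega^\nu$ be the union of the sets $\Omega_i$ in that cluster, and put $F_\nu=f1_{\Omega^\nu}$. By Lemma \ref{boxes}(i), and since $r\leq s$,
\begin{equation}\label{cluster}
\Omega^\nu\subset g_\nu(B_{s^3}).
\end{equation}
Distinct centers satisfy
\begin{equation}\label{apart}
\dist(g_\nu,g_{\nu'})>6C_0C_1\log s .
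\end{equation}
We claim that, for $\nu\neq\nu'$,
\begin{equation}\label{disjoint}
\big|\{|EF_\nu|>s^{-3}\}\cap\{|EF_{\nu'}|>s^{-3}\}\big|<s^{-3}.
\end{equation}

Suppose not, and put $s_1=s^{3C_0}$. Theorem \ref{inverse} gives $g\in G$ such that $g(B_{s_1})$ meets each of $\Omega^\nu$ and $\Omega^{\nu'}$ in measure at least $1/s_1$. By \eqref{cluster} and Lemma \ref{boxes}(ii), both $g_\nu$ and $g_{\nu'}$ are within distance $3C_0C_1\log s$ of $g$. This contradicts \eqref{apart}, and proves \eqref{disjoint}.

Let $Z$ be the union of the sets in \eqref{disjoint}, so that $|Z|\leq r^2s^{-3}\leq1$. Put $F=\sum_\nu F_\nu$. Outside $Z$, at most one of the $|EF_\nu|$ exceeds $s^{-3}$, and so
\[
|EF|\leq\max_\nu|EF_\nu|+r^{-2}.
\]
Since $|Y|\leq r$, the constant $r^{-2}$ has norm at most $1$ in $L^{p_0}(Y)$. Apply Proposition \ref{small} to each $F_\nu$, with $L=s^3$. For every $\epsilon'>0$ we obtain
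\begin{equation}\label{family}
\|EF\|_{L^{p_0}(Y\setminus Z)}\lesssim_{\epsilon'}1+s^{\epsilon'}\Big(\sum_\nu|\Omega^\nu|^{p_0/q_0}\Big)^{1/p_0}\lesssim r^{\epsilon'A^k}.
\end{equation}
The last step uses \eqref{order} and the disjointness of the sets $\Omega^\nu$.

\emph{Step 3: summation.} Let $Y'$ be what remains of $Y$ after removing $\{|Ef_0|>\delta\}$ and the sets $Z$ of all the families. Then $|Y\setminus Y'|\leq1+kr^{1/k}$, and $|E(f-f_0)|>\delta$ on $Y'$. By \eqref{greedy}, \eqref{family} and the triangle inequality,
\[
\delta\,|Y'|^{1/p_0}\lesssim_{\epsilon'}kr^{1/k}r^{\epsilon'A^k}.
\]
Recall that $r=(2N)^{C_0}$. Choosing first $k$ large and then $\epsilon'$ small completes the proof.
\end{proof}

\section{Level set estimate implies scale-invariant restriction}\label{sec:end}

\subsection{The paraboloid}
Assume \eqref{local}, and let $(p,q)$ lie on the scaling line with $p>p_0$. Let $|f|\leq1_\Omega$ with $0<v:=|\Omega|<\infty$, and put $\tilde f(\xi)=f(v^{1/d}\xi)$. By \eqref{sym} and Proposition \ref{level}, for $0<\alpha\leq v$,
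\[
|\{|Ef|>\alpha\}|=v^{-\gamma}|\{|E\tilde f|>\alpha/v\}|\lesssim\alpha^{-p}v^{p-\gamma}=\alpha^{-p}|\Omega|^{p/q}.
\]
For $\alpha>v$ the level set is empty. Thus $E$ is of restricted weak type $(q,p)$ at every point of the scaling line with $p_0<p<\infty$.

This is an open segment, along which both exponents vary. The Marcinkiewicz interpolation theorem for Lorentz spaces \cite[Chapter V, Theorem 3.15]{SW} therefore shows that $E$ maps $L^{q,s}$ to $L^{p,s}$ at each of its points, for every $1\leq s\leq\infty$. Take $s=p$. Since $q\leq p$, this also gives \eqref{par}.

\subsection{The cone}
We follow Nicola \cite{Nicola}. Pitt's inequality \cite{Pitt} states that, for functions on the line,
\[
\|\widehat h\|_{L^p}\lesssim\big\||\lambda|^\beta h\big\|_{L^q}\qquad\text{if }1<q\leq p<\infty\text{ and }\beta:=1-\frac1p-\frac1q\geq0 .
\]
On the scaling line $\beta=(\gamma-1)/p>0$, so it applies.

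By density we may assume that $f$ is smooth and compactly supported in $\{\lambda\neq0\}$. Write $f_\lambda=f(\cdot,\lambda)$, so that
\[
E_{\mathcal C}f(x,y,t)=\int e^{iy\lambda}\,Ef_\lambda(x,t/\lambda)\,\frac{d\lambda}{|\lambda|}.
\]
Apply Pitt's inequality in $y$ and then Minkowski's inequality, which is allowed since $q\leq p$. After rescaling $t$, we get
\[
\|E_{\mathcal C}f\|_{L^p}^q\lesssim\int|\lambda|^{(\beta-1+1/p)q}\,\|Ef_\lambda\|_{L^p}^q\,d\lambda=\int\|Ef_\lambda\|^q_{L^p}\,\frac{d\lambda}{|\lambda|}.
\]
So \eqref{par} implies \eqref{cone} with the same exponents. This completes the proof of Theorem \ref{mainpq}.

\subsection{Bounded data}
It remains to prove Theorem \ref{main}. Statement (b) implies (a) by H\"older's inequality on $B_R$ and on $[-1,1]^d$.

For the converse, and for the cone estimate, it suffices by Theorem \ref{mainpq} to deduce \eqref{local} from (a), with $p_0=q_0=2(d+1)/d$. We use the standard method of random translations.

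By rescaling, (a) also holds for functions supported in $[-2,2]^d$. Interpolating with the trivial bound $\|EF\|_{L^{p_0}(B_R)}\lesssim R^{d+1}\|F\|_{L^1}$, we find for each $\epsilon>0$ an integer $l\geq p_0$ such that
\begin{equation}\label{Ll}
\|EF\|_{L^{p_0}(B_R)}\lesssim_\epsilon R^\epsilon\|F\|_{L^l}
\end{equation}
for all $F$ supported in $[-2,2]^d$.

Let $|f|\leq1_\Omega$, where $\Omega\subset[-1,1]^d$ has positive measure, and put $J=\lceil1/|\Omega|\rceil$. Choose independently $J$ uniformly distributed points $a_j\in[-1,1]^d$ and $J$ random signs $\varepsilon_j$, and set
\[
F=\sum_{j=1}^J\varepsilon_jf(\cdot-a_j).
\]
For each $\xi$, the quantity $|F(\xi)|$ is bounded by a binomial random variable with mean $O(1)$. Hence $\mathbb E\|F\|_{L^l}^l\lesssim_l1$. On the other hand, averaging over the signs and using $p_0\geq2$ and \eqref{sym},
\[
\mathbb E_\varepsilon|EF(x,t)|^{p_0}\geq\sum_{j=1}^J|Ef(x+2tMa_j,t)|^{p_0}.
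\]
Integrate over the ball of radius $(1+2\sqrt d)R$, average over the $a_j$, and apply \eqref{Ll}. This gives $J\|Ef\|^{p_0}_{L^{p_0}(B_R)}\lesssim_\epsilon R^{\epsilon p_0}$, and therefore
\begin{equation}\label{restricted}
\|Ef\|_{L^{p_0}(B_R)}\lesssim_\epsilon R^\epsilon|\Omega|^{1/p_0}.
\end{equation}

Finally, let $f$ be supported in $[-1,1]^d$ with $\|f\|_{L^{p_0}}=1$. The parts of $f$ where $|f|<R^{-(d+1)}$ or $|f|>R^{d+1}$ have $L^1$ norm $\lesssim R^{-(d+1)}$, so the trivial bound handles them. The rest splits into $O(\log2R)$ dyadic level sets, and \eqref{restricted} applies to each. This proves \eqref{local}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Barcelo} B. Barcel\'o, \emph{On the restriction of the Fourier transform to a conical surface}, Trans. Amer. Math. Soc. \textbf{292} (1985), 321--333.

\bibitem{Chung} P.-h. Chung, \emph{The sharp Fourier extension estimate for the sphere}, arXiv:2611.11060.

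\bibitem{DMPS} B. Dodson, J. L. Marzuola, B. Pausader and D. P. Spirn, \emph{The profile decomposition for the hyperbolic Schr\"odinger equation}, Illinois J. Math. \textbf{62} (2018), 293--320.

\bibitem{Hyp} \emph{Fourier restriction for the hyperbolic paraboloid in three dimensions}, preprint, arXiv:2612.41542.

\bibitem{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. \textbf{301} (2022), 1143--1189.

\bibitem{Lee} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3511--3533.

\bibitem{Nicola} F. Nicola, \emph{Slicing surfaces and the Fourier restriction conjecture}, Proc. Edinb. Math. Soc. \textbf{52} (2009), 515--527.

\bibitem{OAI} OpenAI, manuscript on the local smoothing conjecture in all dimensions, October 25, 2026.

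\bibitem{OW} Y. Ou and H. Wang, \emph{A cone restriction estimate using polynomial partitioning}, J. Eur. Math. Soc. \textbf{24} (2022), 3557--3595.

\bibitem{Pitt} H. R. Pitt, \emph{Theorems on Fourier series and power series}, Duke Math. J. \textbf{3} (1937), 747--755.

\bibitem{RV} K. M. Rogers and A. Vargas, \emph{A refinement of the Strichartz inequality on the saddle and applications}, J. Funct. Anal. \textbf{241} (2006), 212--231.

\bibitem{Stein} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. \textbf{35}, Part 1, Amer. Math. Soc., 1979, 3--20.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem{Stovall} B. Stovall, \emph{Scale-invariant Fourier restriction to a hyperbolic surface}, Anal. PDE \textbf{12} (2019), 1215--1224.

\bibitem{Strichartz} R. S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977), 705--714.

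\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.

\bibitem{Vargas} A. Vargas, \emph{Restriction theorems for a surface with negative curvature}, Math. Z. \textbf{249} (2005), 97--111.

\bibitem{XWang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{Wolff} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. \textbf{153} (2001), 661--698.

\end{thebibliography}
\end{document}
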